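# Towers of singular bubbles and the limits of constant mean curvature discs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $H$-system
$$\Delta u=2\,u_x\wedge u_y$$
on the unit disc, whose conformal solutions are surfaces of constant mean curvature one. Brezis and Coron showed in 1985 that solutions with bounded energy and boundary values tending to zero converge to finite connected unions of unit spheres containing the origin. They asked whether every such union is a limit. This was known when all the spheres pass through the origin.

We give a positive answer for every such union, with solutions that are conformal immersions bounded by asymptotically round Jordan curves. We regard the Gauss equation as a two-component Toda system and build exact solutions by repeatedly placing a more concentrated bubble at a singular point of a less concentrated one.

## 1. Introduction

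This paper deals with the *$H$-system* on the unit disc $D\subset\mathbb R^2=\mathbb C$,
$$\Delta u=2\,u_x\wedge u_y,\qquad u:\overline D\to\mathbb R^3. \tag{1.1}$$
A non-constant solution which is *conformal*, that is,
$$|u_x|^2-|u_y|^2=u_x\cdot u_y=0, \tag{1.2}$$
parametrizes a possibly branched surface of constant mean curvature one. Its area is then
$$\mathcal A(u)=\frac12\int_D|\nabla u|^2 .$$

Solutions of (1.1) with given boundary values are critical points of $\mathcal A(u)+\frac23\int_D u\cdot u_x\wedge u_y$. For small non-constant data there are at least two: a local minimizer [11] and a *large solution* [3, 17, 18]. When the data vanish, the only solution is $u\equiv0$ [20]. Large solutions must therefore lose compactness as the data tend to zero.

This loss of compactness was described by Brezis and Coron [4]. Let us call *configuration* a finite connected union of unit spheres of $\mathbb R^3$, at least one of which passes through the origin. Suppose that $u_n$ solves (1.1), that $\mathcal A(u_n)$ is bounded, and that $u_n|_{\partial D}\to0$ in $H^{1/2}\cap L^\infty$. They proved that, along a subsequence, the images $u_n(\overline D)$ converge either to $\{0\}$ or to a configuration. They then asked whether the converse holds (see also the introduction of [5]):

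> *Is every configuration the limit of such a sequence?*

Let us recall what is known. The large solution produces a single sphere, and its asymptotics were studied by Isobe [12]. Chanillo and Malchiodi [5] gave a positive answer when **all** the spheres pass through the origin. They used a finite-dimensional reduction with bubbles of degree one at distinct points, without imposing (1.2). They left the general case open and suggested that it might be reached through bubbles of higher degree and different orders of concentration. Solutions with bubbles of higher degree were recently constructed by Fang, Wei, Zheng and Zhou [8]. Reductions around such bubbles are delicate, since from degree three on they can be degenerate [10]. To our knowledge the question has remained open for configurations containing a sphere that misses the origin, with or without conformality.

Our main result answers it in general, within the class of immersed surfaces.

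**Theorem 1.1.** *Let $\mathcal S$ be any configuration. There exist an integer $m\ge1$, positive numbers $r_n\to0$ and smooth immersions $u_n:\overline D\to\mathbb R^3$ solving (1.1) and (1.2) such that:*

1. *$u_n(\overline D)\to\mathcal S$ in the Hausdorff distance;*
2. *$\mathcal A(u_n)\to4\pi m$;*
3. *$u_n/r_n$ converges in $C^\infty_{loc}(\overline D\setminus\{0\})$ to an injective conformal linear map $\mathbb R^2\to\mathbb R^3$.*

*In particular $u_n|_{\partial D}\to0$ in $C^\infty$, and for large $n$ the boundary $u_n(\partial D)$ is an asymptotically round Jordan curve.*

Together with [4], this identifies the possible limits: they are exactly $\{0\}$ and the configurations. The list is the same for general solutions of (1.1) and for immersed constant mean curvature discs.

The boundary does not have to shrink. Let $S_1\subset\mathcal S$ be a unit sphere through the origin. Let $\sigma:\mathbb C\cup\{\infty\}\to S_1$ be an inverse stereographic projection with $\sigma(0)=0$, oriented so that it solves (1.1). For $r>0$, the map $\kappa_r(z)=\sigma(rz)$ parametrizes a spherical cap.

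**Theorem 1.2.** *There is an integer $m\geq 1$, depending only on $\mathcal S$ and $S_1$, with the following property. For every $r>0$ there exist smooth immersions $u_n:\overline D\to\mathbb R^3$ solving (1.1) and (1.2) such that*
$$u_n\to\kappa_r\ \text{ in }C^\infty_{loc}(\overline D\setminus\{0\}),\qquad u_n(\overline D)\to\mathcal S,\qquad \mathcal A(u_n)\to\mathcal A(\kappa_r)+4\pi m .$$

Thus an immersed constant mean curvature disc whose boundary is arbitrarily close to a given round circle can have arbitrarily large diameter. Theorem 1.1 also passes to other domains.

**Corollary 1.3.** *Let $\Omega$ be a compact connected Riemann surface with non-empty smooth boundary, for instance the closure of a smooth bounded planar domain. Every configuration is the Hausdorff limit of the images of conformal, possibly branched, solutions of the $H$-system on $\Omega$, with bounded area and with boundary values tending to zero in $C^\infty$.*

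**Remark 1.4.** The spheres may meet at arbitrary angles, and no balancing or genericity condition is required. In our construction they are covered many times, and $m$ is exponential in the number of spheres. We do not determine which multiplicities can occur.

Let us give an interpretation of the construction. Consider a non-spherical conformal solution $u$ with unit normal $\nu$. Write $e^{v_0}|dz|^2$ and $e^{v_1}|dz|^2$ for the metrics induced by $u$ and by the parallel surface $u+\nu$. The Gauss equation is the Toda system
$$\begin{cases}-\Delta v_0=2e^{v_0}-2e^{v_1}-4\pi\sum_p\delta_p,\\[2pt] -\Delta v_1=2e^{v_1}-2e^{v_0}-4\pi\sum_q\delta_q,\end{cases} \tag{1.3}$$
where $p$ and $q$ run over the branch points of the two surfaces, counted with multiplicity.

Our construction has an analogue in the work of Jevnikar, Kallel and Malchiodi [13] on the $SU(3)$ Toda system. They describe the interaction of the two components by a topological join whose parameter compares the two scales of concentration. Their key observation is that a much more concentrated component acts on the other one as a Dirac mass. Accordingly, their test functions superpose regular bubbles and *singular bubbles*, that is, solutions of the Liouville equation with a Dirac source.

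In (1.3), a bubble of mass $4\pi$ in one component acts on the other exactly as a branch point of order two. One can therefore hope to trade branch points for bubbles. We show that this trade can be made exactly and repeated any number of times. The proof has four ingredients.

- *Two kinds of bubbles* (Section 2). A bubble of $v_0$ is a unit sphere. A bubble of $v_1$ collapses to a point of $\mathbb R^3$, but along it the normal takes every direction. Alternating the two kinds allows us to pass between spheres that meet at any angle.

- *An exact insertion of singular bubbles* (Propositions 3.1 and 3.2). At a point where both components are sufficiently singular, we insert a bubble of either kind. It has a singular point of its own at a prescribed position, ready to receive the next one.

- *A tower built over a spherical cap* (Section 4). It visits all the spheres of $\mathcal S$ while the boundary stays close to a simple circle.

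- *A parity condition* (Propositions 3.2 and 3.3). All branch points of the surface are kept of even order. At the end they can be traded for bubbles of $v_1$, which leaves an immersion.

Exact solutions are written by means of the loop group representation of Dorfmeister, Pedit and Wu [7] and the Sym–Bobenko formula [2]. Poles of potentials that give rise to smooth surfaces were studied in [6], and Traizet [19] used this representation to construct surfaces close to a sphere. Multiply covered spheres joined by Enneper-type necks appear in the surfaces of Wente [21] and Kapouleas [15]. For blow-up and bubble towers in the sinh-Gordon equation, see [14, 9].

Section 2 collects the facts on loop groups that we need. Section 3 contains the insertion procedure, and Section 4 prepares the tower. The theorems are proved in Section 5. A standard computation is postponed to the Appendix.

### Notation

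We write $z=x+iy$, and a prime denotes the derivative of a holomorphic function. The Hausdorff distance is $d_H$. We set
$$E_{12}=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad E_{21}=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad H=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad e=\frac i2H .$$
We identify $\mathbb R^3$ with $\mathfrak{su}(2)$ in such a way that $X\cdot Y=-2\operatorname{tr}(XY)$ and $X\wedge Y=[X,Y]$. Then $e$ is a unit vector.

For $g\in SL(2,\mathbb C)$, we denote by $[g]\in\mathbb P^1$ the line spanned by the first column of $g$, and we put $o=[1:0]$. The loop parameter is $\lambda=e^{i\theta}\in S^1$. A loop-valued map is called smooth if it is jointly smooth in its argument and in $\lambda$.

## 2. Preliminaries

The material of this section is standard, see [2, 7, 16]. We give details in order to fix the conventions.

### 2.1. Loop groups and the two kinds of bubbles

Let $\mathcal G=C^\infty(S^1,SL(2,\mathbb C))$ and $\mathcal K=C^\infty(S^1,SU(2))$. Let $\mathcal B\subset\mathcal G$ be the subgroup of loops that extend holomorphically to $|\lambda|<1$ and are upper triangular at $\lambda=0$. For $B\in\mathcal B$ we put $\mu(B)=B_{11}|_{\lambda=0}$.

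The only deep result that we use is the Iwasawa decomposition. The following form is [16, Theorem 8.1.1], combined with the Gram–Schmidt process at $\lambda=0$.

**Theorem 2.1** ([16]). *Every $\Theta\in\mathcal G$ can be written uniquely as $\Theta=FB$ with $F\in\mathcal K$, $B\in\mathcal B$ and $\mu(B)>0$. The factors depend smoothly on $\Theta$.*

With this notation, define $\Pi:\mathcal G\to\mathbb R^3\times S^2$ by
$$\Pi(\Theta)=\big(-(\partial_\theta F)F^{-1},\ FeF^{-1}\big)\Big|_{\theta=0}.$$
Multiplying $\Theta$ on the right by an element of $\mathcal B$ multiplies $F$ on the right by a constant diagonal matrix of $SU(2)$. Hence
$$\Pi(\Theta B)=\Pi(\Theta)\qquad\text{for all }B\in\mathcal B. \tag{2.1}$$

We think of $p=(X,\nu)\in\mathbb R^3\times S^2$ as a point together with a unit normal. Through $p$ there pass two *lines*,
$$L_0(p)=\{(X+\nu-\nu',\nu'):\nu'\in S^2\},\qquad L_1(p)=\{X\}\times S^2 .$$
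The first is the unit sphere $T(p)$ centred at $X+\nu$, together with its inner normals. The second lies over the single point $X$.

These lines correspond to two homomorphisms $\iota_0,\iota_1:SL(2,\mathbb C)\to\mathcal G$, given by
$$\iota_0\begin{pmatrix}g_{11}&g_{12}\\g_{21}&g_{22}\end{pmatrix}=\begin{pmatrix}g_{22}&\lambda^{-1}g_{21}\\\lambda g_{12}&g_{11}\end{pmatrix},\qquad \iota_1(g)=g .$$
Both send $SU(2)$ into $\mathcal K$ and upper triangular matrices into $\mathcal B$. By (2.1), the formula
$$\Pi_j(\Theta,[g])=\Pi(\Theta\,\iota_j(g))$$
defines a smooth map on $\mathcal G\times\mathbb P^1$, and $\Pi_j(\Theta,o)=\Pi(\Theta)$.

**Lemma 2.2.** *Let $F\in\mathcal K$ and $p=\Pi(F)$. Then $\Pi_j(F,\cdot)$ is a bijection from $\mathbb P^1$ onto $L_j(p)$. Its first component is a conformal diffeomorphism onto $T(p)$ if $j=0$, and is constant if $j=1$.*

*Proof.* Write $p=(X,\nu)$. Take $g\in SU(2)$ and let $h$ be the value of $\iota_j(g)$ at $\lambda=1$. The second component of $\Pi(F\iota_j(g))$ is
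$$\nu'=F(1)\,heh^{-1}F(1)^{-1}.$$
Up to an isometry of $S^2$, the map $[g]\mapsto\nu'$ is the standard conformal identification $[g]\mapsto geg^{-1}$ of $\mathbb P^1$ with $S^2$.

If $j=1$, the loop $\iota_1(g)$ is constant, so the first component is $X$. If $j=0$, then $\iota_0(g)=\exp(-\theta e)\,h\exp(\theta e)$, so the first component is
$$X+F(1)\,(e-heh^{-1})\,F(1)^{-1}=X+\nu-\nu' .\qquad\blacksquare$$

### 2.2. Frames and constant mean curvature surfaces

Let $\mathfrak b$ be the Lie algebra of $\mathcal B$. It consists of the smooth traceless loops that extend holomorphically to $|\lambda|<1$ and whose lower left entry vanishes at $\lambda=0$. Set
$$f_0=\lambda^{-1}E_{12},\qquad f_1=E_{21},\qquad \mathfrak h=\mathbb Cf_0\oplus\mathbb Cf_1\oplus\mathfrak b .$$
Note that $f_j^2=0$ and $\iota_j(1+wE_{21})=1+wf_j$. For $B\in\mathcal B$ we have
$$B^{-1}f_0B=\lambda^{-1}\begin{pmatrix}B_{21}B_{22}&B_{22}^2\\-B_{21}^2&-B_{21}B_{22}\end{pmatrix},\qquad B^{-1}f_1B=\begin{pmatrix}-B_{11}B_{12}&-B_{12}^2\\B_{11}^2&B_{11}B_{12}\end{pmatrix}. \tag{2.2}$$
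Since $B_{21}$ vanishes at $\lambda=0$, it follows that
$$B^{-1}f_0B\in\mu(B)^{-2}f_0+\mathfrak b,\qquad B^{-1}f_1B\in\mu(B)^{2}f_1+\mathfrak b . \tag{2.3}$$

**Definition 2.3.** A *frame* is a smooth map $\Phi:\mathbb C\to\mathcal G$, holomorphic in $z$, whose *potential* $\xi=\Phi^{-1}\Phi'$ takes values in $\mathfrak h$. We write
$$\xi=a_0f_0+a_1f_1+\beta,\qquad\beta(z)\in\mathfrak b,$$
and call the entire functions $a_0,a_1$ the *coefficients* of $\Phi$. The *surface* of $\Phi$ is the first component $u$ of $(u,\nu)=\Pi\circ\Phi$.

The frame is *even* if $a_0$ is the square of an entire function. It is *$k$-branched* if both $a_0$ and $a_1$ are $O(z^{k-1})$ at $z=0$.

**Proposition 2.4** ([2, 7]). *The surface of a frame is a smooth solution of (1.1) and (1.2). It fails to be an immersion exactly at the zeros of $a_0$.*

The proof is recalled in the Appendix. There we also see that the zeros of $a_0$ and $a_1$ are the sources in (1.3).

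Let $B(z)\in\mathcal B$ depend holomorphically on $z$ in some open set. Replacing $\Phi$ by $\Phi B$ is called a *gauge transformation*. By (2.1) it does not change $\Pi\circ\Phi$. The new potential is $B^{-1}\xi B+B^{-1}B'$. By (2.3) it takes values in $\mathfrak h$, and its coefficients are
$$\big(\mu(B)^{-2}a_0,\ \mu(B)^2a_1\big). \tag{2.4}$$
In particular, gauge transformations defined on all of $\mathbb C$ preserve evenness and the orders of the zeros of $a_0$ and $a_1$.

**Lemma 2.5.** *Let $\Phi$ be a frame and $z_0\in\mathbb C$. After a gauge transformation defined on $\mathbb C$, we can assume that*
$$\Phi(z_0)\in\mathcal K,\qquad \xi=B^{-1}(\alpha_0f_0+\alpha_1f_1)B .$$
*Here $B:\mathbb C\to\mathcal B$ is holomorphic with $B(z_0)=1$, and $\alpha_j$ is an entire function with the same zeros as $a_j$, counted with multiplicity.*

*Proof.* By Theorem 2.1, a constant gauge transformation gives $\Phi(z_0)\in\mathcal K$. Write the resulting potential as $\alpha_0f_0+\alpha_1f_1+\beta$, and solve $B'=-\beta B$ with $B(z_0)=1$. Since $\beta\in\mathfrak b$, the solution takes values in $\mathcal B$. The frame $\Phi B$ has the required potential. $\blacksquare$

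## 3. Trading branch points for bubbles

### 3.1. The general construction

Fix $z_0\in D$, $j\in\{0,1\}$, an integer $d\ge1$ and $t\in\mathbb C$. For $0<\varepsilon\le1$ set
$$P_\varepsilon(z)=(z-z_0)^d+t\varepsilon^2,\qquad N_\varepsilon(z)=1+\frac{\varepsilon^2}{P_\varepsilon(z)}f_j .$$
The factor $N_\varepsilon$ represents a bubble of kind $j$ and degree $d$, concentrated at scale $\varepsilon^{2/d}$. It has poles. The next proposition gives a condition under which they are invisible on the surface.

**Proposition 3.1.** *Let $\Phi$ be a frame with potential $\xi$ and surface $u$. Assume that $\Phi(z_0)\in\mathcal K$, and let $p=\Pi(\Phi(z_0))$. For $0<\varepsilon\leq 1$ let $\xi_\varepsilon:\mathbb C\to\mathfrak h$ be holomorphic, with coefficients $a_{0,\varepsilon},a_{1,\varepsilon}$. Suppose that*
$$\hat\xi_\varepsilon:=N_\varepsilon\,\xi_\varepsilon\,N_\varepsilon^{-1}\quad\text{extends smoothly to }(\varepsilon,z)\in[0,1]\times\mathbb C,\text{ with }\hat\xi_0=\xi . \tag{3.1}$$
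*Then there are frames $\Psi_\varepsilon$, with surfaces $u_\varepsilon$, that have the following properties.*

*(a) One has $\Pi(\Psi_\varepsilon(z_0))=\Pi_j(\Phi(z_0),[t:1])$. The coefficients of $\Psi_\varepsilon$ are*
$$\tilde a_j=P_\varepsilon^2\,a_{j,\varepsilon}-\varepsilon^2d\,(z-z_0)^{d-1},\qquad \tilde a_{1-j}=P_\varepsilon^{-2}\,a_{1-j,\varepsilon}. \tag{3.2}$$

*(b) As $\varepsilon\to0$, one has $u_\varepsilon\to u$ in $C^\infty_{loc}(\mathbb C\setminus\{z_0\})$.*

*(c) As $\varepsilon\to0$, one has*
$$\begin{aligned}&u_\varepsilon(\overline D)\to u(\overline D)\cup T(p),&&\mathcal A(u_\varepsilon)\to\mathcal A(u)+4\pi d&&\text{if }j=0,\\ &u_\varepsilon(\overline D)\to u(\overline D),&&\mathcal A(u_\varepsilon)\to\mathcal A(u)&&\text{if }j=1.\end{aligned}$$

*Proof.* **Step 1: the frames.** The extension $\hat\xi_\varepsilon$ is traceless and entire in $z$. Let $\hat\Phi_\varepsilon:\mathbb C\to\mathcal G$ solve
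$$\hat\Phi_\varepsilon'=\hat\Phi_\varepsilon\hat\xi_\varepsilon,\qquad\hat\Phi_\varepsilon(z_0)=\Phi(z_0).$$
This solution is smooth in $(\varepsilon,z)\in[0,1]\times\mathbb C$, and $\hat\Phi_0=\Phi$. For $\varepsilon>0$ define the entire map
$$\Psi_\varepsilon=\hat\Phi_\varepsilon\;\iota_j\begin{pmatrix}P_\varepsilon&-\varepsilon^{-2}\\ \varepsilon^2&0\end{pmatrix}.$$
Where $P_\varepsilon\neq0$ we have
$$\begin{pmatrix}P_\varepsilon&-\varepsilon^{-2}\\ \varepsilon^2&0\end{pmatrix}=\begin{pmatrix}1&0\\ \varepsilon^2/P_\varepsilon&1\end{pmatrix}\begin{pmatrix}P_\varepsilon&-\varepsilon^{-2}\\0&1/P_\varepsilon\end{pmatrix}.$$
On this set $\Psi_\varepsilon$ is therefore a gauge transform of $\hat\Phi_\varepsilon N_\varepsilon$. The gauge has $\mu=P_\varepsilon^{-1}$ if $j=0$, and $\mu=P_\varepsilon$ if $j=1$. The potential of $\hat\Phi_\varepsilon N_\varepsilon$ is
$$N_\varepsilon^{-1}\hat\xi_\varepsilon N_\varepsilon+N_\varepsilon^{-1}N_\varepsilon'=\xi_\varepsilon-\frac{\varepsilon^2P_\varepsilon'}{P_\varepsilon^2}\,f_j\in\mathfrak h .$$
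By (2.4), the potential of $\Psi_\varepsilon$ lies in $\mathfrak h$ and has the coefficients (3.2) wherever $P_\varepsilon\ne0$. Since $\mathfrak h$ is closed, the same holds at the zeros of $P_\varepsilon$ by continuity. Hence $\Psi_\varepsilon$ is a frame.

By the definition of $\Pi_j$,
$$\Pi(\Psi_\varepsilon(z))=\Pi_j\big(\hat\Phi_\varepsilon(z),\ell_\varepsilon(z)\big),\qquad \ell_\varepsilon(z)=[P_\varepsilon(z):\varepsilon^2]. \tag{3.3}$$
Evaluating at $z_0$ completes the proof of (a).

**Step 2: convergence of the maps and of their images.** Let $W(\varepsilon,z,\ell)$ be the first component of $\Pi_j(\hat\Phi_\varepsilon(z),\ell)$. It is smooth on $[0,1]\times\mathbb C\times\mathbb P^1$, and
$$u_\varepsilon(z)=W(\varepsilon,z,\ell_\varepsilon(z)),\qquad W(0,z,o)=u(z).$$
The map $W(0,z_0,\cdot)$ is described by Lemma 2.2. Moreover,
$$\ell_\varepsilon(z)=\omega\Big(\frac{z-z_0}{\varepsilon^{2/d}}\Big),\qquad\omega(\zeta)=[\zeta^d+t:1],$$
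where $\omega$ is a rational map of degree $d$ with $\omega(\infty)=o$.

Thus $\ell_\varepsilon\to o$ in $C^\infty_{loc}(\mathbb C\setminus\{z_0\})$, which gives (b). Since $\omega(\mathbb C)=\mathbb P^1\setminus\{o\}$, the graphs of $\ell_\varepsilon$ over $\overline D$ converge in the Hausdorff distance to
$$(\overline D\times\{o\})\cup(\{z_0\}\times\mathbb P^1).$$
By the uniform continuity of $W$ on compact sets, $u_\varepsilon(\overline D)$ converges to $u(\overline D)\cup W(0,z_0,\mathbb P^1)$. The last set is $T(p)$ if $j=0$, and $\{u(z_0)\}$ if $j=1$.

**Step 3: the area.** By the chain rule, $\nabla u_\varepsilon=Y_\varepsilon+Z_\varepsilon$. Here $Y_\varepsilon$ is the derivative of $W$ in its second argument and $Z_\varepsilon=d_\ell W\circ\nabla\ell_\varepsilon$, both evaluated at $(\varepsilon,z,\ell_\varepsilon(z))$.

The term $Y_\varepsilon$ is uniformly bounded on $D$ and tends to $\nabla u$ at every $z\ne z_0$. Hence $\frac12\int_D|Y_\varepsilon|^2\to\mathcal A(u)$.

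Next, $|Z_\varepsilon|\le C|\nabla\ell_\varepsilon|$. The functions $|\nabla\ell_\varepsilon|$ are bounded in $L^2(D)$ and tend to zero locally uniformly away from $z_0$, so they tend to zero in $L^1(D)$. Hence $\int_DY_\varepsilon\cdot Z_\varepsilon\to0$.

Finally, substitute $z=z_0+\varepsilon^{2/d}\zeta$ and use dominated convergence, with majorant $C|\nabla\omega|^2$. This gives
$$\frac12\int_D|Z_\varepsilon|^2\to\frac12\int_{\mathbb C}\big|\nabla_\zeta\,W(0,z_0,\omega(\zeta))\big|^2 .$$
By Lemma 2.2, the limit is $4\pi d$ if $j=0$ and $0$ if $j=1$. $\blacksquare$

### 3.2. Inserting a singular bubble

We now verify (3.1) at a point where both coefficients vanish to high order. Part of this zero is spent on cancelling the poles of $N_\varepsilon$. The rest is kept for the next bubble.

**Proposition 3.2.** *Let $d\geq 1$ be odd, and let $\Phi$ be an even, $3d$-branched frame. Set $p=\Pi(\Phi(0))$, and choose $j\in\{0,1\}$ and $p'\in L_j(p)\setminus\{p\}$. Then there are even, $d$-branched frames $\Psi_\varepsilon$ with*
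$$\Pi(\Psi_\varepsilon(0))=p',$$
*whose surfaces satisfy (b) and (c) of Proposition 3.1 with $z_0=0$.*

*Proof.* Put $\Phi$ in the form of Lemma 2.5 at $z_0=0$. The whole potential is then divisible by $z^{3d-1}$:
$$\xi=z^{3d-1}\eta,\qquad\eta:\mathbb C\to\mathfrak h\ \text{ holomorphic}.$$
Let $\eta_0,\eta_1$ be the coefficients of $\eta$. Since $\Phi$ is even and $3d-1$ is an even integer, $\eta_0=s^2$ for an entire function $s$.

By Lemma 2.2 and because $p'\ne p$, there is $t\in\mathbb C$ with $\Pi_j(\Phi(0),[t:1])=p'$. With this $t$, define
$$\xi_\varepsilon=z^{d-1}P_\varepsilon^2\,\eta+\gamma_\varepsilon f_j,\qquad \gamma_\varepsilon=\begin{cases}2i\sqrt d\;\varepsilon\,z^{d-1}s&\text{if }j=0,\\0&\text{if }j=1.\end{cases}$$
We have $N_\varepsilon^{\pm1}=P_\varepsilon^{-1}(P_\varepsilon\pm\varepsilon^2f_j)$, and $N_\varepsilon$ commutes with $f_j$. Therefore
$$\hat\xi_\varepsilon=z^{d-1}(P_\varepsilon+\varepsilon^2f_j)\,\eta\,(P_\varepsilon-\varepsilon^2f_j)+\gamma_\varepsilon f_j .$$
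This is smooth in $(\varepsilon,z)$ and equals $z^{3d-1}\eta=\xi$ at $\varepsilon=0$. So (3.1) holds, and Proposition 3.1 gives frames $\Psi_\varepsilon$ with $\Pi(\Psi_\varepsilon(0))=p'$.

It remains to compute the coefficients from (3.2). If $j=0$, then
$$\tilde a_0=z^{d-1}\big(P_\varepsilon^4s^2+2i\sqrt d\,\varepsilon P_\varepsilon^2s-d\varepsilon^2\big)=z^{d-1}\big(P_\varepsilon^2s+i\sqrt d\,\varepsilon\big)^2,\qquad \tilde a_1=z^{d-1}\eta_1 .$$
If $j=1$, then
$$\tilde a_0=z^{d-1}s^2,\qquad \tilde a_1=z^{d-1}\big(P_\varepsilon^4\eta_1-d\varepsilon^2\big).$$
In both cases $\Psi_\varepsilon$ is $d$-branched. It is even because $d-1$ is even. $\blacksquare$

The only purpose of the term $\gamma_\varepsilon$ is to complete the square. Without it, $\tilde a_0$ would in general have simple zeros, which the next proposition could not remove.

### 3.3. Removing branch points

A double zero of $a_0$ can be exchanged for a regular bubble of the second kind, whatever the behaviour of $a_1$. This changes neither the limit of the images nor that of the areas.

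**Proposition 3.3.** *Let $\Phi$ be a frame whose coefficient $a_0$ vanishes to order at least two at $z_0\in D$. Then there are frames $\Psi_\varepsilon$ whose surfaces satisfy (b) and (c) of Proposition 3.1 with $j=1$. Their coefficient $\tilde a_0$ equals $a_0/(z-z_0)^2$, up to a nowhere vanishing factor.*

*Proof.* Put $\Phi$ in the form of Lemma 2.5 at $z_0$, and write $w=z-z_0$. Take $j=1$, $d=1$, $t=0$ and $\xi_\varepsilon=\xi$. Since $f_1\xi f_1=\xi_{12}f_1$,
$$\hat\xi_\varepsilon=\xi+\frac{\varepsilon^2}{w}\,[f_1,\xi]-\frac{\varepsilon^4}{w^2}\,\xi_{12}\,f_1 .$$
We have $\alpha_0=O(w^2)$ and $B(z_0)=1$. Hence $\xi(z_0)=\alpha_1(z_0)f_1$, and so $[f_1,\xi]=O(w)$. By (2.2),
$$\xi_{12}=\alpha_0\lambda^{-1}B_{22}^2-\alpha_1B_{12}^2=O(w^2).$$
Thus (3.1) holds, and the conclusion follows from Proposition 3.1 and (3.2). $\blacksquare$

## 4. The data of the tower

Fix a configuration $\mathcal S$ and a unit sphere $S_1\subset\mathcal S$ through the origin. Its centre $c_1$ is a unit vector. We set $p_0=(0,c_1)$, so that $T(p_0)=S_1$.

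### 4.1. A chain of lines through the configuration

**Lemma 4.1.** *There are $L\ge1$, points $p_1,\dots,p_L\in\mathbb R^3\times S^2$ and indices $j_1,\dots,j_L\in\{0,1\}$ such that*
$$p_i\in L_{j_i}(p_{i-1})\setminus\{p_{i-1}\}\quad(1\le i\le L),\qquad \bigcup_{i:\ j_i=0}T(p_{i-1})=\mathcal S .$$

*Proof.* Since $\mathcal S$ is connected, we can list all its spheres, with repetitions if necessary, as $T_1=S_1,T_2,\dots,T_M$, in such a way that consecutive spheres are distinct and intersect. Let $c_k$ be the centre of $T_k$.

Put $X_0=0$. Choose $X_k\in T_k\cap T_{k+1}$ for $1\le k<M$, any $X_M\in T_M$, and points $Y_k\in T_k\setminus\{X_{k-1},X_k\}$. For $k=1,\dots,M$ perform the moves
$$(X_{k-1},c_k-X_{k-1})\longrightarrow(Y_k,c_k-Y_k)\longrightarrow(X_k,c_k-X_k)\longrightarrow(X_k,c_{k+1}-X_k),$$
omitting the last one when $k=M$. The first two moves take place on the line of kind $0$ over $T_k$. The third takes place on the line of kind $1$ over $X_k$. Each move joins two distinct points. $\blacksquare$

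### 4.2. The base of the tower

The tower has to start from a highly branched frame, while the boundary curve must stay simple. We achieve both by adding full copies of $S_1$ to a cap.

Choose a constant $F_0\in SU(2)$ with $F_0eF_0^{-1}=c_1$, so that $\Pi(F_0)=p_0$. The first component of $\Pi_0(F_0,[1:\zeta])$ is an inverse stereographic projection onto $S_1$. It vanishes at $\zeta=0$. It solves (1.1), being the surface of the frame $F_0(1+\zeta f_0)$. Multiplying $F_0$ on the right by a diagonal matrix of $SU(2)$ rotates the variable $\zeta$. So we may assume that this map is the $\sigma$ of Theorem 1.2.

**Lemma 4.2.** *Let $q\ge3$ be odd and let $r>0$. For small $\delta>0$ there are even, $q$-branched frames $\Phi_\delta$ with $\Pi(\Phi_\delta(0))=p_0$, whose surfaces satisfy $u_\delta(\overline D)=S_1$. As $\delta\to0$,*
$$u_\delta\to\kappa_r\ \text{ in }C^\infty_{loc}(\overline D\setminus\{0\}),\qquad\mathcal A(u_\delta)\to\mathcal A(\kappa_r)+4\pi(q-1).$$

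*Proof.* The polynomials
$$Q_1=(z+\delta)^q-z^q,\qquad Q_2=rq\delta\,z^q$$
are coprime. Hence they form the first column of a polynomial matrix $g(z)$ of determinant one. Set $\Phi_\delta=F_0\,\iota_0(g)$.

The lower left entry of $g^{-1}g'$ is $Q_1Q_2'-Q_1'Q_2$, and the differential of $\iota_0$ sends the upper triangular part of $g^{-1}g'$ into $\mathfrak b$. So $\Phi_\delta$ is a frame, with
$$a_0=Q_1Q_2'-Q_1'Q_2=rq^2\delta^2\,z^{q-1}(z+\delta)^{q-1},\qquad a_1=0 .$$
It is even and $q$-branched. Its surface is $u_\delta=\sigma\circ R$, where $R=Q_2/Q_1$ has degree $q$. Since $[g(0)]=o$, we have $\Pi(\Phi_\delta(0))=p_0$.

In the variable $w=1/z$,
$$\frac1R=\frac{(1+\delta w)^q-1}{rq\delta}\longrightarrow\frac wr\qquad\text{locally uniformly in }w\in\mathbb C .$$
This gives the convergence to $\kappa_r$. It also shows that, for small $\delta$, the map $R$ is injective and unramified on $\{|z|\ge1\}\cup\{\infty\}$. As $q>1$, the map $R$ then takes every value in $D$, and so $u_\delta(\overline D)=S_1$.

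Finally, the total area of $\sigma\circ R$ on the Riemann sphere is $4\pi q$, and the part outside $D$ tends to $4\pi-\mathcal A(\kappa_r)$. $\blacksquare$

## 5. Proof of the main results

*Proof of Theorem 1.2.* Let $(p_i)$ and $(j_i)$ be given by Lemma 4.1, and set
$$d_i=3^{L-i}\quad(0\le i\le L),\qquad m=d_0-1+\sum_{i:\ j_i=0}d_i .$$
Fix $r>0$ and $n\ge2$, and let $K_n=\{1/n\le|z|\le1\}$. Choose $\tau\in(0,n^{-2}]$ so small that every map within distance $\tau$ of $\kappa_r$ in $C^1(K_n)$ is an immersion on $K_n$.

Given a compact set $\mathcal Z\subset\mathbb R^3$ and a number $A$, we say that a frame with surface $u$ *approximates* $(\mathcal Z,A)$ if
$$\|u-\kappa_r\|_{C^n(K_n)}+d_H\big(u(\overline D),\mathcal Z\big)+|\mathcal A(u)-A|<\tau. \tag{5.1}$$
It suffices to find a frame that approximates $(\mathcal S,\mathcal A(\kappa_r)+4\pi m)$ and whose coefficient $a_0$ has no zeros in $\overline D$. By Proposition 2.4, its surface can then be taken as $u_n$.

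**Step 1: building the tower.** For $0\le i\le L$ put
$$\mathcal Z_i=S_1\cup\bigcup_{k\le i,\ j_k=0}T(p_{k-1}),\qquad A_i=\mathcal A(\kappa_r)+4\pi\Big(d_0-1+\sum_{k\le i,\ j_k=0}d_k\Big).$$
We claim that there is an even, $d_i$-branched frame $\Phi^i$ that approximates $(\mathcal Z_i,A_i)$ and satisfies $\Pi(\Phi^i(0))=p_i$.

For $i=0$ this follows from Lemma 4.2, with $q=d_0$ and $\delta$ small. Suppose that $\Phi^{i-1}$ has been constructed. Since $d_{i-1}=3d_i$, Proposition 3.2 applies to it with $d=d_i$, $j=j_i$ and $p'=p_i$. It gives even, $d_i$-branched frames $\Psi_\varepsilon$ with $\Pi(\Psi_\varepsilon(0))=p_i$.

Adding the same compact set to two compact sets does not increase their Hausdorff distance, and the inequality (5.1) is strict. By (b) and (c), $\Psi_\varepsilon$ therefore approximates $(\mathcal Z_i,A_i)$ for small $\varepsilon$. This proves the claim.

For $i=L$ we obtain an even frame that approximates $(\mathcal S,\mathcal A(\kappa_r)+4\pi m)$.

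**Step 2: removing the branch points.** By the choice of $\tau$ and Proposition 2.4, the coefficient $a_0$ of $\Phi^L$ has no zeros in $K_n$. Hence it has finitely many zeros in $\overline D$. They all lie in $\{|z|<1/n\}$ and have even order.

Apply Proposition 3.3 at one of these zeros. For small $\varepsilon$, the new frame still approximates $(\mathcal S,\mathcal A(\kappa_r)+4\pi m)$. The order of the chosen zero has dropped by two, the other zeros are unchanged, and no new zero has appeared. After finitely many such steps, $a_0$ has no zeros in $\overline D$. $\blacksquare$

*Proof of Theorem 1.1.* The integer $m$ does not depend on $r$. For each $n\geq 2$, carry out the preceding construction with $r=r_n=1/n$, and call the resulting immersion $u_n$.

Since $\mathcal A(\kappa_{r_n})\to0$, properties 1 and 2 follow from (5.1). Since $\tau\le r_n^2$, we also have
$$\big\|u_n/r_n-\kappa_{r_n}/r_n\big\|_{C^n(K_n)}\le r_n .$$
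As $r\to 0$, the maps $\kappa_r/r$ converge in $C^\infty(\overline D)$ to the injective conformal linear map $d\sigma(0)$. This proves property 3.

In particular, the curves $r_n^{-1}u_n|_{\partial D}$ converge smoothly to an embedded round circle. They are therefore embedded for large $n$. $\blacksquare$

*Proof of Corollary 1.3.* By a theorem of Ahlfors [1], there is a holomorphic branched covering $\varphi:\Omega\to\overline D$ of finite degree, smooth up to the boundary, with $\varphi(\partial\Omega)=\partial D$. Let $u_n$ be as in Theorem 1.1.

Equations (1.1) and (1.2) are preserved by holomorphic changes of variable, so the maps $u_n\circ\varphi$ are conformal solutions on $\Omega$. They have the same images as $u_n$, their areas are $\deg\varphi\cdot\mathcal A(u_n)$, and their boundary values tend to zero in $C^\infty$. $\blacksquare$

## 6. Appendix: proof of Proposition 2.4

Write $\Phi=FB$ as in Theorem 2.1, and set $\rho=\mu(B)>0$. Since $\Phi$ is holomorphic,
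$$U:=F^{-1}F_z=B\xi B^{-1}-B_zB^{-1},\qquad V:=F^{-1}F_{\bar z}=-B_{\bar z}B^{-1}\in\mathfrak b .$$
By (2.3), $U\in af_0+bf_1+\mathfrak b$, where
$$a=\rho^2a_0,\qquad b=\rho^{-2}a_1 .$$
Since $F$ is unitary, $U=-V^*$ on $|\lambda|=1$. Thus $U$ has no positive Fourier modes in $\lambda$, and its constant term is lower triangular. It follows that, for some function $k(z)$,
$$U=\lambda^{-1}aE_{12}+bE_{21}+kH,\qquad V=-\lambda\bar aE_{21}-\bar bE_{12}-\bar kH .$$
In the compatibility condition $U_{\bar z}-V_z=[U,V]$, the coefficient of $\lambda^{-1}$ and the diagonal part give
$$a_{\bar z}=2\bar k\,a,\qquad k_{\bar z}+\bar k_z=|b|^2-|a|^2. \tag{6.1}$$

Next, we have
$$\partial_z\big((\partial_\theta F)F^{-1}\big)=F(\partial_\theta U)F^{-1},$$
and the analogous formula holds for $\partial_{\bar z}$ and $V$. From now on we evaluate at $\lambda=1$. We obtain
$$u_z=ia\,FE_{12}F^{-1},\qquad u_{\bar z}=i\bar a\,FE_{21}F^{-1}.$$
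Since $E_{12}^2=0$, we have $u_z\cdot u_z=0$, which is (1.2).

Using $[u_z,u_{\bar z}]=\frac i2\,u_x\wedge u_y$ and $\nu=\frac i2FHF^{-1}$, we find
$$u_x\wedge u_y=4|a|^2\,\nu .$$
So $u$ is an immersion exactly where $a_0\ne0$. Finally, $[V,E_{12}]=\bar aH-2\bar kE_{12}$, and the first equation in (6.1) yields
$$\Delta u=4iF\big(a_{\bar z}E_{12}+a[V,E_{12}]\big)F^{-1}=4i|a|^2FHF^{-1}=8|a|^2\nu=2\,u_x\wedge u_y .$$
This is (1.1). $\blacksquare$

For completeness we derive (1.3), which is not used in the proofs. Assume that neither $a_0$ nor $a_1$ vanishes identically. From $\nu_z=F[U,e]F^{-1}$ we get $(u+\nu)_z=ib\,FE_{21}F^{-1}$. Hence
$$e^{v_0}=4\rho^4|a_0|^2,\qquad e^{v_1}=4\rho^{-4}|a_1|^2 .$$
The first equation in (6.1) gives $\bar k=(\log\rho)_{\bar z}$. The second then becomes $\Delta\log\rho=2(|b|^2-|a|^2)$. This is (1.3), with sources at the zeros of $a_0$ and $a_1$.
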